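# Eventual smoothness of the free boundary for the porous medium equation with fractional pressure

Claude

*Autonomous unpublished manuscript*

**Abstract.** The free boundary of the porous medium equation with fractional pressure,
$$\partial_tu=\operatorname{div}\big(u\nabla(-\Delta)^{-s}u\big)\ \text{ on }\mathbb R^n,\qquad 0<s<1,\ n\ge2,$$
is studied for large times. We show that every weak solution with a bounded, compactly supported initial value becomes classical after a finite time: the free boundary is a $C^\infty$ hypersurface, and $u^{1/(1-s)}$ is strictly concave in $x$ and $C^\infty$ up to it. No regularity, nondegeneracy or smallness of the initial value is assumed. This extends to the nonlocal equation the theorem of Kienzler, Koch and Vázquez for $s=0$.

The linearized problem is treated by Grubb's decomposition of transmission spaces into a supported part and a weighted Poisson part. It is connected with weak solutions by a second tool, a comparison principle for upper barriers $\phi_+^{1-s}$ with $\phi$ concave.

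## 1. Introduction

Caffarelli and Vázquez introduced in [CV11a] the equation
$$\partial_tu=\operatorname{div}\big(u\nabla(-\Delta)^{-s}u\big),\qquad u(0)=u_0\ge0.\tag{1.1}$$
We take $n\ge2$ and $0<s<1$, and write $a=1-s$ throughout. A *weak solution* is a nonnegative distribution solution that is continuous in $t$ with values in $L_1(\mathbb R^n)$, and that on compact time intervals $I$ is bounded and belongs to $L_2(I;H^a(\mathbb R^n))$. Then $\nabla(-\Delta)^{-s}u\in L_2(I;H^s(\mathbb R^n))$, and the mass is constant. Such solutions exist for bounded $u_0$ with compact support [CV11a, Th. 4.1], and those constructed there propagate with finite speed. Thus there is a free boundary $\partial\{u>0\}$.

Hölder continuity of $u$ was shown in [CSV13], [CV16]. Convergence to a self-similar solution was shown in [CV11b], with a rate for $n=1$ in [CHSV15], and the profile was found explicitly by Biler, Imbert and Karch [BIK15]. The classical solutions of [CJ21] and the stability theorem of [JQWZ26] require more smoothness across the free boundary than this profile has. For $n=1$, $s=\frac12$, the equation describes free convolution with the semicircle law and can be analysed by complex methods [B97]. For $n\ge2$ and general $u_0$, the regularity of the free boundary has to our knowledge remained open. A main obstacle is the lack of a general comparison principle.

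For the local equation, $s=0$, smoothness of the free boundary for nondegenerate data is due to Daskalopoulos and Hamilton [DH98] for short times and to Koch [K99] for large times. Eventual concavity is due to Lee and Vázquez [LV03]. Kienzler, Koch and Vázquez [KKV18] proved eventual smoothness for all compactly supported data; see [LWZ26] for a recent development. We obtain the corresponding result for (1.1) in Theorem 1.4.

Our starting point is Grubb's analysis [G26], building on [G15], [G19], of the solution spaces for fractional-order operators. Their elements are sums of a supported function of full regularity and a power of the boundary distance $d$ times a Poisson lifting. The first term can be divided by powers of $d$, with an exact count of derivatives. We use this for the negative power $d^{-s}$. When a density behaving like $d^a$ is perturbed, the Poisson term accounts for the motion of its boundary.

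It is convenient to rescale. Let $\Omega$ be the unit ball and $U=(1-|x|^2)_+^a$. Since $(-\Delta)^aU$ is a positive constant in $\Omega$ (see [BIK15]), there is a $c_*>0$ such that the kernel $K$ of $c_*(-\Delta)^{-s}$ satisfies $\nabla K*U+x=0$ in $\Omega$. Put
$$u(t,x)=c_*L^{2a}\ell^{-n}\mu\big(\log\ell,\,x/(L\ell)\big),\qquad \ell=(1+(n+2a)t)^{1/(n+2a)},\tag{1.2}$$
with the constant $L$ chosen so that $\int\mu=\int U$. Calling the new variables $(t,x)$ again, we get
$$\partial_t\mu=\operatorname{div}\big(\mu(\nabla K*\mu+x)\big).\tag{1.3}$$
Weak solutions of (1.3) are defined as above. The equation is invariant under $\mu\mapsto\mu_R=R^{2a}\mu(t,x/R)$, and the profiles $U_R=(R^2-|x|^2)^a_+$ are stationary.

There are three tasks:

1) To prove estimates up to the boundary for the linearization of (1.3), with linear ("tame") dependence on high norms of the coefficients.

2) To compare weak solutions from above with smooth approximate solutions.

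3) To combine the two in an iteration that converges to the weak solution.

On the linear operators, with the spaces $E_k$ and $W^1$ of Section 2:

**Theorem 1.1.** *Let $k\ge2$ be an integer. Convolution with $K$, followed by restriction to $\Omega$, maps $E_k$ homeomorphically onto $\overline H^{k+s}(\Omega)$. If $q\in W^1$ and $\operatorname{div}(U\nabla q)\in E_k$, then $q\in\overline H^{k+s+a/2}(\Omega)$. Both statements persist, with tame estimates, under changes of variables close to the identity.*

The precise versions are Theorems 3.2 and 3.4. On upper barriers, as a special case of Theorem 5.2:

**Theorem 1.2.** *Let $\phi$ be concave as in Hypothesis 5.1, and let $\phi_+^a$ be a strict supersolution of (1.3), in the sense that $\mathcal N\phi>0$ in (5.1). A weak solution that starts below $\phi_+^a$ stays below it.*

These tools show that a one-sided flatness condition implies smoothness:

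**Theorem 1.3.** *There is an $\varepsilon_*=\varepsilon_*(n,s)>0$ with the following property. Let $\mu$ be a weak solution of (1.3) on $[0,2]$ with $\int\mu=\int U$ and $\mu(0)\le U_{1+\varepsilon}$, where $0<\varepsilon\le\varepsilon_*$. Then $\mu=\phi_+^a$ for $1\le t\le2$, with*
$$\|\phi-(1-|x|^2)\|_{C^k([1,2]\times\mathbb R^n)}\le C_k\varepsilon^{1/2}\quad\text{for all }k.\tag{1.4}$$

The main result is:

**Theorem 1.4.** *Let $0\le u_0\not\equiv0$ be bounded with compact support. There is a $T_0$, depending only on $n$, $s$, $\int u_0$, $\sup u_0$ and the diameter of $\operatorname{supp}u_0$, such that every weak solution of (1.1) satisfies for $t>T_0$:*

$1^\circ$ *The free boundary is a $C^\infty$ hypersurface in space-time. The function $u^{1/(1-s)}$ is $C^\infty$ on $\{u>0\}$ up to the free boundary, and its spatial gradient does not vanish on the free boundary.*

$2^\circ$ *The support of $u(t)$ is strictly convex, and $u(t)^{1/(1-s)}$ is strictly concave on it.*

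$3^\circ$ *In the variables of (1.3), $\mu^{1/a}-(1-|x|^2)$ and each of its derivatives are $O(e^{-\gamma t})$ on $\{\mu>0\}$, for some $\gamma=\gamma(n,s)>0$.*

$4^\circ$ *A weak solution that agrees with $u$ at some time $t>T_0$ agrees with it at all later times.*

Nothing is claimed about regularity before $T_0$, and we do not try to optimize $\gamma$.

**Plan of the paper.** Section 2 introduces the spaces and recalls the decomposition. Section 3 contains the elliptic estimates, and Section 4 treats the linearized evolution. Section 5 proves the comparison principle, and Section 6 proves Theorems 1.3 and 1.4. The Appendix establishes a Kato inequality for weak solutions.

## 2. Preliminaries

### 2.1 Function spaces

Let $d\in C^\infty(\overline\Omega)$ be positive in $\Omega$ and equal to $1-|x|$ near $\partial\Omega$. As in [G26], $\overline H^m$ is the space of restrictions to $\Omega$ of $H^m(\mathbb R^n)$, with norm $\|\cdot\|_m$, and $\dot H^m$ is the subspace of $H^m(\mathbb R^n)$ supported in $\overline\Omega$. The spaces $\overline H^m$ and $\dot H^{-m}$ are dual. Restriction and extension by zero are denoted $r^+$ and $e^+$.

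Expressions such as $\operatorname{div}(d^aF)$ are distributions on $\mathbb R^n$, formed after extension by zero. A subscript $\circ$ indicates the subspace of elements with integral zero, and $\Pi$ subtracts the mean over $\Omega$. We denote by $\mathcal E$ a Seeley extension operator, bounded in all the norms used below.

By [G26, Th. 5.4, 5.5], the multiplications
$$d^{-l}\colon\dot H^{m+l}\to\dot H^m,\qquad d^{\,l}\colon\dot H^m\to\dot H^m\qquad(l,m\ge0)\tag{2.1}$$
are bounded.

Let $W^k$ be the space of $q$ with $d^{a/2}\partial^\beta q\in L_2(\Omega)$ for $|\beta|\le k$; it contains $C^\infty(\overline\Omega)$ as a dense subset. By duality, (2.1) gives $W^0\subset\overline H^{-a/2}$. Applying this to the derivatives, we get
$$W^{k+1}\subset\overline H^{k+1-a/2}=\overline H^{k+s+a/2}.\tag{2.2}$$
In particular $W^1$ is compactly embedded in $L_2$, so $\|\nabla q\|_{W^0}$ is an equivalent norm on $W^1_\circ$.

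Fix an integer $N>2/a$. For functions of $(t,x)\in\mathbb R^{1+n}$, with dual variables $(\xi_0,\xi)$, set
$$|f|_m=\|w^m\hat f\|_{L_2},\qquad w=\langle\xi_0\rangle^N+\langle\xi\rangle .$$
A time derivative has order $1/N$ in this scale, and $\sup|f|\le C|f|_{n+1}$. For an interval $I$ with $1\le|I|\le2$, let $|f|_{m,I}$ be the restriction norm on $I\times\Omega$. It is equivalent to the norm of $L_2(I;\overline H^m)\cap H^{Nm}(I;L_2(\Omega))$, and it satisfies the usual interpolation inequalities, uniformly in $I$.

### 2.2 The transmission spaces

For real $k\ge0$ we write
$$E_k=H^{(-s)(k-s)}(\overline\Omega)=\Lambda_+^{(s)}e^+\overline H^k$$
for the $(-s)$-transmission space of [G15]. Here $\Lambda_+^{(s)}$ is a fixed isomorphism of $\dot H^0$ onto $\dot H^{-s}$. Thus $E_0=\dot H^{-s}$, the scale interpolates like $\overline H^k$, and $\bigcap_kE_k$ is dense in each of its spaces. We use the following known results.

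**Proposition 2.1.** $1^\circ$ [G15, Th. 4.2] *Let $l\in\{0,1\}$, and let $\kappa\in C^\infty(\mathbb R^n\setminus0)$ be homogeneous of degree $2s+l-n$, with $\kappa(-z)=(-1)^l\kappa(z)$. Then $g\mapsto r^+(\kappa*g)$ is bounded from $E_k$ to $\overline H^{k+s+l}$.*

$2^\circ$ [G15, Th. 4.4] *Let $\kappa(z)=K(Az)$ with an invertible matrix $A$. If $g\in E_0$ and $r^+(\kappa*g)\in\overline H^{k+s}$, then $g\in E_k$.*

$3^\circ$ [G19, Th. 3.10], [G26, Th. 3.5] *For integers $k\ge1$ there is a topological direct sum*
$$E_k=\dot H^{k-s}\ \dot+\ d^{-s}\mathcal K\prod_{0\le j<k}H^{k-j-1/2}(\partial\Omega).\tag{2.3}$$
*Here $\mathcal K$ is a Poisson operator, bounded into $\overline H^k$, and is a right inverse of $\varrho\colon v\mapsto(\partial_\nu^jv|_{\partial\Omega})_{j<k}$.*

The cited theorems apply since convolution with $\kappa$ is, on bounded sets, a classical pseudodifferential operator of order $-2s-l$. Its symbol has parity $(-1)^l$, so it is of type $-s$. In $2^\circ$ the symbol is a multiple of $|A^{-T}\xi|^{-2s}$, which has factorization index $-s$.

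**Lemma 2.2.** *Let $k\ge1$ be an integer.*

$1^\circ$ *There are continuous inclusions $d^{-s}\overline H^k\subset E_k\subset d^{-s}\overline H^{k-s}$. Hence $\bigcap_k E_k=d^{-s}C^\infty(\overline\Omega)$.*

$2^\circ$ *Each $g\in E_k$ can be written as*
$$g=\operatorname{div}(d^aF)+d^aF_0,\qquad\|F\|_k+\|F_0\|_{k-1}\le C_k\|g\|_{E_k}.\tag{2.4}$$

*Proof.* $1^\circ$. For $v\in\overline H^k$, the function $v-\mathcal K\varrho v$ lies in $\dot H^k$. Its product with $d^{-s}$ lies in $\dot H^{k-s}$ by (2.1), so $d^{-s}v\in E_k$ by (2.3). The second inclusion follows from (2.3) and $d^s\dot H^{k-s}\subset\dot H^{k-s}$.

$2^\circ$. Write $g=g_1+d^{a-1}v$ with $g_1\in\dot H^{k-s}$ and $v\in\overline H^k$. By (2.1), $d^{-a}g_1\in\dot H^{k-1}$. Take
$$F=a^{-1}v\nabla d,\qquad F_0=d^{-a}g_1+v(1-|\nabla d|^2)/d-\operatorname{div}F,$$
the last divergence being formed in $\Omega$. $\square$

By the closed graph theorem, the operator norm in Proposition 2.1 $1^\circ$ is bounded by a constant times
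$$|\kappa|=\|\kappa\|_{C^{n_k}(S^{n-1})},$$
for some integer $n_k$. Indeed, for $g$ in the dense subset $d^{-s}C^\infty(\overline\Omega)$, the function $r^+(\kappa*g)\in L_1(\Omega)$ depends continuously on $\kappa$. The size of $n_k$ will play no role.

## 3. Tame elliptic estimates

### 3.1 The Riesz potential in curved coordinates

Consider kernels $\kappa(x,y,z)$ that are smooth for $z\ne0$, and are even and homogeneous of degree $2s-n$ in $z$. Put
$$T_\kappa g(x)=\int_\Omega\kappa(x,y,x-y)g(y)\,dy,\qquad x\in\Omega.$$
Let $n_0=2n+4$. At a given level $k$, let $\langle\kappa\rangle_l$ be the supremum of $|\partial_{x,y}^\beta\partial_z^{\beta'}\kappa|$ over $|x|,|y|\le2$, $|z|=1$, $|\beta|\le n_0+l$ and $|\beta'|\le\max_{j\le k}n_j$.

**Lemma 3.1.** *For $k=0$ and for integers $k\ge2$,*
$$\|T_\kappa g\|_{k+s}\le C_k\big(\langle\kappa\rangle_0\|g\|_{E_k}+\langle\kappa\rangle_k\|g\|_{E_0}\big).\tag{3.1}$$
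*If $k\ge2$ and $\kappa(x,x,z)=0$, then for every $\theta>0$,*
$$\|T_\kappa g\|_{k+s}\le\theta\langle\kappa\rangle_0\|g\|_{E_k}+C_{k,\theta}\langle\kappa\rangle_k\|g\|_{E_0}.\tag{3.2}$$

*Proof.* We may take $g=d^{-s}v$ with $v$ smooth. Let $e_\xi=e^{ix\cdot\xi}$. We use $\|e_\xi f\|_m\le C(\|f\|_m+\langle\xi\rangle^m\|f\|_0)$, and the fact that multiplication by $e_\xi$ has norm $O(\langle\xi\rangle^s)$ in $\overline H^s$ and in $E_0$.

For $k=0$, cut $\kappa$ off in $(x,y)$, write it as a Fourier integral in these variables, and apply Proposition 2.1 $1^\circ$.

Let $k\ge2$. If $\kappa$ is independent of $y$, write it after a cutoff as $\int e_\xi(x)\kappa_\xi(z)\,d\xi$. Then
$$\|T_\kappa g\|_{k+s}\le C_k\int|\kappa_\xi|\big(\|g\|_{E_k}+\langle\xi\rangle^{k+s}\|g\|_{E_0}\big)\,d\xi,\tag{3.3}$$
which gives (3.1). After subtraction of $\kappa(x,x,z)$, it remains to show (3.2).

Normalize so that $\langle\kappa\rangle_0=1$, and write $\langle\kappa\rangle_k=\lambda^k$. By Taylor's formula, $\kappa=\sum_i(x_i-y_i)\kappa_i$. Thus $T_\kappa$ is also defined by the kernel $\sum_i z_i\kappa_i$, which is odd of degree $2s+1-n$. After a cutoff, this kernel equals $\iint e_\xi(x)e_{\xi'}(y)\kappa_{\xi\xi'}(z)\,d\xi\,d\xi'$, where
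$$|\kappa_{\xi\xi'}|\le C\omega^{-2n-3}\min\{1,(\lambda/\omega)^k\},\qquad\omega=\langle(\xi,\xi')\rangle.$$
By Proposition 2.1 $1^\circ$ with $l=1$, and Lemma 2.2 $1^\circ$,
$$\begin{aligned}
\|e_\xi\,r^+(\kappa_{\xi\xi'}*(e_{\xi'}g))\|_{k+s}
&\le C|\kappa_{\xi\xi'}|\big(\|e_{\xi'}g\|_{E_{k-1}}+\omega^{k+s}\|e_{\xi'}g\|_{E_0}\big)\\
&\le C|\kappa_{\xi\xi'}|\big(\|v\|_{k-1}+\omega^{k-1}\|v\|_0+\omega^{k+2s}\|g\|_{E_0}\big).
\end{aligned}$$
Integration gives
$$\|T_\kappa g\|_{k+s}\le C\big(\|v\|_{k-1}+\lambda^{k-1}\|v\|_0+\lambda^k\|g\|_{E_0}\big).$$
Lemma 2.2 $1^\circ$ gives $\|v\|_{k-s}\le C\|g\|_{E_k}$ and $\|v\|_0\le C\|g\|_{E_1}$. Since $k-1<k-s$, interpolation bounds the first two terms by $\theta\|g\|_{E_k}+C_\theta\lambda^k\|g\|_{E_0}$. $\square$

In the rest of this section, $X$ is a smooth map of $\mathbb R^n$ to itself, equal to the identity for $|x|\ge2$, such that
$$|DX-\mathrm{Id}|\le\tfrac12,\qquad[X]_0\le2,\qquad\text{where }[X]_k=1+\|X-\mathrm{id}\|_{C^{n_0+1+k}}.$$
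We write $X_\#$ for the push-forward of densities. Define
$$G_Xg(x)=\int K(X(x)-X(y))g(y)\,dy.$$
On $\Omega$ this is $T_{\kappa_X}g$, where
$$\kappa_X=K(A(x,y)z),\qquad A(x,y)=\int_0^1DX(y+t(x-y))\,dt.$$
The chain rule and interpolation give $\langle\kappa_X\rangle_l\le C_k[X]_l$ for $l\le k$.

**Theorem 3.2.** *For $k=0$ and for integers $k\ge2$, $G_X\colon E_k\to\overline H^{k+s}$ is a homeomorphism, and so is $\Pi G_X\colon E_{k,\circ}\to\overline H^{k+s}_\circ$. The inverse $M_X$ of the latter satisfies*
$$\|M_Xq\|_{E_k}\le C_k\big(\|q\|_{k+s}+[X]_k\|q\|_s\big).\tag{3.4}$$
*It is symmetric, and $\langle M_Xq,q\rangle\simeq\|q\|_s^2$ uniformly in $X$.*

*Proof.* The form $\langle G_Xg,g\rangle$ is a positive multiple of $\int|\xi|^{-2s}|\widehat{X_\#g}|^2\,d\xi$. It dominates $\|g\|_{E_0}^2$, because bi-Lipschitz maps act boundedly on $H^s(\mathbb R^n)$. All statements for $k=0$ then follow from the Lax–Milgram lemma.

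Let $k\ge2$. For a constant matrix $A$, the operator $G_A$ with kernel $K(Az)$ is likewise bijective for $k=0$, hence at level $k$ by Proposition 2.1 $2^\circ$. By continuity in $A$, the inverses are uniformly bounded for $|A-\mathrm{Id}|\le\frac12$.

Take a finite partition of unity $\{\chi_i\}$ on $\overline\Omega$, subordinate to balls of radius $r$ with centers $x_i$. Let $\tilde\chi_i=\tilde\chi((x-x_i)/r)$ equal $1$ on the $i$-th ball, where $\tilde\chi\in C_0^\infty$ is fixed. With $A_i=DX(x_i)$, write
$$K(A_iz)\chi_i(y)=\chi_i(x)\kappa_X+\kappa_i'(x,z)\chi_i(y)+\kappa_i'',\qquad\kappa_i'=\tilde\chi_i(x)\big(K(A_iz)-K(DX(x)z)\big).$$
Then $\kappa_i''$ vanishes for $x=y$. The $x$-derivatives of $\kappa_i'$ of order $j\le n+1$ are $O(r^{1-j})$, so $\int|\kappa'_{i,\xi}|\,d\xi\le C_kr$. Hence (3.2) and (3.3) give, for $g\in d^{-s}C^\infty(\overline\Omega)$,
$$\|\chi_ig\|_{E_k}\le C_kr\|\chi_ig\|_{E_k}+\theta\|g\|_{E_k}+C_{k,r,\theta}\big(\|G_Xg\|_{k+s}+[X]_k\|g\|_{E_0}\big).$$
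Fix $r$ with $C_kr\le\frac12$, sum over $i$, and then take $\theta$ small. We obtain
$$\|g\|_{E_k}\le C_k\big(\|G_Xg\|_{k+s}+[X]_k\|G_Xg\|_s\big).$$
Surjectivity follows by the method of continuity along $\mathrm{id}+t(X-\mathrm{id})$. Finally, $G_XM_Xq-q$ is a constant of size $O(\|q\|_s)$, which gives (3.4). $\square$

### 3.2 The degenerate differential operator

Put $Q=DX^TDX$ and
$$B_Xq=-\operatorname{div}(UQ^{-1}\nabla q).$$
By the Lax–Milgram lemma, $B_X$ maps $W^1_\circ$ homeomorphically onto its dual. This dual contains $E_{0,\circ}$ by (2.2).

**Lemma 3.3.** *Let $k\ge1$, $q\in W^1$ and $B_Xq=\operatorname{div}(d^aF)+d^aF_0$, with $F\in W^k$ and $F_0\in W^{k-1}$. Then*
$$\|q\|_{W^{k+1}}\le C_k\big(\|F\|_{W^k}+\|F_0\|_{W^{k-1}}+[X]_k\|q\|_0\big).$$

*Proof.* Write $UQ^{-1}=d^a\mathbf A$. By induction on $k$ we may assume $q\in W^k$. After localization, the only nonstandard case is that of compactly supported functions on a half-space, with $d=x_n$.

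Tangential difference quotients and the energy inequality bound, in $W^0$, the derivatives of $q$ of order $k+1$ that contain at most one $\partial_n$.

For the others, put $\mathbf j=\mathbf A\nabla q+F$ and $H=F_0+\sum_{i<n}\partial_i\mathbf j_i$. The equation states that $\partial_n(e^+x_n^a\mathbf j_n)=-e^+x_n^aH$ on $\mathbb R^n$. Integrating from $x_n=0$, dividing by $x_n^a$ and differentiating, we get
$$\partial_n\mathbf j_n=-H+a\int_0^1t^aH(x',tx_n)\,dt.$$
The dilation has norm $t^{-(1+a)/2}$ in $W^0$. Hence
$$\|\partial^\beta\partial_n\mathbf j_n\|_{W^0}\le C\|\partial^\beta H\|_{W^0},\qquad|\beta|=k-1.$$
When $\beta_n=l$, this controls $\mathbf A_{nn}\partial^\beta\partial_n^2q$ by the data, lower-order terms, and derivatives of order $k+1$ containing at most $l+1$ normal derivatives. Induction on $l$ shows that $q\in W^{k+1}$.

The lower-order terms, from the cutoffs and from Leibniz' rule, are bounded by
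$$C\sum_{j=0}^k\|\mathbf A\|_{C^{1+j}}\|q\|_{k-j}\le C\big(\|q\|_k+[X]_k\|q\|_0\big).$$
Here $\|q\|_k$ is absorbed by (2.2) and interpolation. $\square$

**Theorem 3.4.** *If $k\ge1$, $q\in W^1$ and $B_Xq\in E_k$, then*
$$\|q\|_{k+s+a/2}\le C_k\big(\|B_Xq\|_{E_k}+[X]_k\|q\|_0\big).\tag{3.5}$$

*Proof.* Combine (2.4), Lemma 3.3 and (2.2). $\square$

Thus $B_X^{-1}M_X$ gains $a/2$ derivatives up to the boundary, for every $s\in(0,1)$.

## 4. The linearized problem

From now on $X$ depends on time.

**Hypothesis 4.1.** *$X(t,x)=x+Y(t,x)$ on $\mathbb R^{1+n}$, where $Y$ vanishes for $|x|\ge2$, all norms $|Y|_k$ are finite, and $|Y|_c\le\delta$.*

The large integer $c$ and the small number $\delta$ depend only on $n$ and $s$, and will be adjusted finitely many times. In particular they are independent of $k$.

Let $c_0=n_0+n+3$. For a given integer $k\ge2$, put $\lambda=(1+|Y|_{c_0+k+1})^{1/(k+1)}$. Interpolation and Sobolev embedding give
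$$\|\partial_t^jY(t)\|_{C^{n_0+1+l}}\le C_k\lambda^{l+(j-1)_+/N}\quad\text{when }l+(j-1)_+/N\le k+1.\tag{4.1}$$
By the chain rule, the same bound holds for $\langle\partial_t^j\kappa_X\rangle_l$ and for $\|\partial_t^jQ^{-1}\|_{C^{n_0+l}}$.

### 4.1 The evolution equation

We abbreviate $M=M_{X(t)}$ and $B=B_{X(t)}$.

**Proposition 4.2.** *Assume Hypothesis 4.1. Let $I=[t_0,t_1]$ with $1\le|I|\le2$, and let $\nu\in\{0,1\}$. For $F\in C^\infty(I\times\overline\Omega)^n$ and $q^0\in C^\infty_\circ(\overline\Omega)$, the problem*
$$M\partial_tq+\nu\dot Mq+Bq=\operatorname{div}(UF),\qquad q(t_0)=q^0,\tag{4.2}$$
*has a solution $q\in C^\infty(I\times\overline\Omega)$ with mean zero. Moreover:*

$1^\circ$ *If $\tau>0$ and $I'=[t_0+\tau,t_1]$ has length at least $1$, then*
$$|q|_{k,I'}\le C_k\tau^{-C_k}\Big(|F|_{k+c,I}+(1+|Y|_{k+c})\big(|F|_{0,I}+\|q^0\|_s\big)\Big).\tag{4.3}$$

$2^\circ$ *There is a $k_0=k_0(n,s)\ge2$ such that $\|q\|_{C^2(I\times\Omega)}\le C\|q^0\|_{C^{k_0}}$ when $F=0$ and $\nu=0$.*

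*Proof. Energy inequalities.* Write $h$ for the right-hand side, $q_j=\partial_t^jq$, and $\|\cdot\|_*$ for the norm dual to that of $W^1_\circ$. Let $\Lambda=\lambda^{1/N}$. By (4.1) and Lemma 3.1, the $i$-th time derivatives of $M\colon\overline H^s_\circ\to E_0$ and of $B\colon W^1_\circ\to(W^1_\circ)^*$ are $O(\Lambda^{i-1})$ for $1\le i\le N(k+1)+1$.

For $j\le N(k+1)$, differentiation of (4.2) therefore gives
$$\|Mq_{j+1}+(j+\nu)\dot Mq_j+Bq_j\|_*\le CS_j,\qquad S_j=\sum_{i\le j}\|\partial_t^ih\|_*+\sum_{i<j}\Lambda^{j-i}\|q_i\|_{W^1}.$$
Pairing with $q_j$, and using the same formula with $j-1$, we get
$$\frac d{dt}\langle Mq_j,q_j\rangle+C^{-1}\|q_j\|_{W^1}^2\le C\langle Mq_j,q_j\rangle+CS_j^2,\tag{4.4}$$
$$\langle Mq_j,q_j\rangle\le CS_j\|q_j\|_{W^1}\qquad(j\ge1).\tag{4.5}$$

*Existence.* By Section 3, the equation determines formal derivatives $q_j(t_0)\in C^\infty(\overline\Omega)$. Subtracting a Borel sum, we reduce to $q^0=0$ and a right-hand side in $\bigcap_kC^\infty(I;E_{k,\circ})$ that is flat at $t_0$. The Galerkin approximations are then flat at $t_0$ and satisfy (4.4). So there is a solution in $C^\infty(I;W^1_\circ)$.

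The operators
$$M\colon\overline H^{k+s}_\circ\to E_{k,\circ},\qquad B^{-1}\colon E_{k,\circ}\to\overline H_\circ^{k+s+a/2}$$
depend smoothly on $t$ for $k=0,2,3,\dots$. For $B^{-1}$ we use here that $B^{-1}\partial_t^iB$ is bounded in $W_\circ^{k+1}$ by Lemma 3.3. By interpolation the same holds for all real $k\ge0$. Each use of
$$q=B^{-1}(h-M\partial_tq-\nu\dot Mq)$$
now gains $a/2$ derivatives, so $q$ is smooth.

*Proof of $1^\circ$.* It suffices to take $k\ge2$. Let $D_0=|F|_{0,I}+\|q^0\|_s$. By (4.4), $\|q\|_{L_2(I;W^1)}\le CD_0$. For $j\ge1$, multiply (4.4) by the square of a cutoff function in $t$, and use (4.5) for the term containing its derivative. Induction over nested intervals gives
$$\|q_j\|_{L_2(I';W^1)}\le C_k\tau^{-j}\big(|F|_{j/N,I}+\lambda^{j/N}D_0\big),\qquad j\le N(k+1).\tag{4.6}$$

Put $m=k+s+a/2$. We have $\dot M=-M\Pi\dot G_XM$, and $\|\operatorname{div}(UF)\|_{E_k}\le C\|F\|_{k+1}$ by Lemma 2.2. So (3.1), (3.4) and (3.5) give, at each time,
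$$\|q\|_m\le C_k\Big(\|F\|_{k+1}+\sum_{j=0,1}\big(\|q_j\|_{m-a/2}+\lambda^k\|q_j\|_{W^1}\big)\Big).$$
Together with (4.6), this yields
$$|q|_{m,I'}\le C_k|q|_{m-a/2+1/N,I'}+C_k\tau^{-N(k+1)}\big(|F|_{k+1,I}+\lambda^{k+1}D_0\big).$$
Since $1/N<a/2$, the first term is absorbed by interpolation, and (4.3) follows.

*Proof of $2^\circ$.* Take $k=n+3$. Here $\partial_tq=-\Pi G_XBq$. Hence the finitely many norms $\|q_j(t_0)\|_s$, $j\le N(k+1)$, are bounded by $C\|q^0\|_{C^{k_0}}$ when $k_0$ and $c$ are large. Integrate (4.4) from $t_0$ without cutoffs, and conclude as in $1^\circ$. $\square$

We fix $k_0$ and require from now on that $c\ge k_0+n+3$.

### 4.2 Correction of an approximate solution

The density $\rho=X_\#U$ moves with velocity $\partial_tX\circ X^{-1}$. It solves (1.3) if
$$\Phi(X)=DX^T\partial_tX+\nabla\big(G_XU+\tfrac12|X|^2\big)\tag{4.7}$$
vanishes in $\Omega$. Note that $\Phi(\mathrm{id})=0$ in $\Omega$.

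Write a variation of $X$ as $DX\eta$, and put $g=-\operatorname{div}(U\eta)$. This is a form of Alinhac's good unknown [A89]. Then
$$\Phi'(X)(DX\eta)=Q\partial_t\eta+\nabla G_Xg+\mathcal L_\eta\Phi(X),\tag{4.8}$$
where $\mathcal L_\eta\Phi=(\eta\cdot\nabla)\Phi+D\eta^T\Phi$ is the Lie derivative of a 1-form.

Indeed, the variation of $DX^T\partial_tX$ is $Q\partial_t\eta+\mathcal L_\eta(DX^T\partial_tX)$. The variation of $K(X(x)-X(y))$ is obtained by applying $\eta(x)\cdot\nabla_x+\eta(y)\cdot\nabla_y$. We integrate by parts in $y$, first with $K$ regularized; this is allowed since $e^+U\eta\in W^{1,1}(\mathbb R^n)$. It follows that $P=G_XU+\frac12|X|^2$ has the variation $\eta\cdot\nabla P+G_Xg$, which gives (4.8).

Let $I$, $I'$, $\tau$ be as in Proposition 4.2, and let $g_0\in C_0^\infty(\Omega)$ have mean zero. Write $\Phi=\Phi(X)$. Solve (4.2) with $\nu=1$, $F=Q^{-1}\Phi$ and $q^0=\Pi G_{X(t_0)}g_0$, and define
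$$g=Mq,\qquad\eta(t)=\big(Q^{-1}\nabla B^{-1}g\big)(t_1)+\int_t^{t_1}Q^{-1}(\nabla q+\Phi)\,dt'.\tag{4.9}$$
Then $g(t_0)=g_0$ and
$$\partial_tg+Bq=\operatorname{div}(UQ^{-1}\Phi),\qquad g=-\operatorname{div}(U\eta),\qquad Q\partial_t\eta+\nabla G_Xg=-\Phi.\tag{4.10}$$
The middle identity holds because its two sides agree at $t_1$ and have the same time derivative. Let $Z$ be the extension by $\mathcal E$ of $DX\eta$ from $I'\times\Omega$ to $\mathbb R^{1+n}$.

**Lemma 4.3.** *If $\|g_0\|_{E_0}\le1$, then for all integers $k\ge0$,*
$$|\Phi|_{k,I}+|\eta|_{k,I'}+|Z|_k\le C_k\tau^{-C_k}(1+|Y|_{k+c}),\tag{4.11}$$
$$|\eta|_{0,I'}+|Z|_0\le C\tau^{-C}\big(|\Phi|_{c,I}+\|g_0\|_{E_0}\big).\tag{4.12}$$
*If also $X+Z'$ satisfies Hypothesis 4.1, then*
$$\|\Phi(X+Z')\|_{C^1(I'\times\Omega)}\le C\big(|\eta|_{c,I'}|\Phi|_{c,I}+|Z'-Z|_{c,I'}+|Z'|_c^2\big).\tag{4.13}$$

*Proof.* Since $U\in\bigcap_kE_k$, the bound for $\Phi$ follows from Lemma 3.1, applied to the kernels $\partial_t^j\kappa_X$, and from (4.1).

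By (4.1) and Leibniz' rule, multiplication by $Q^{-1}$ or $DX$ takes $f$ to a function whose $k$-th norm is at most $C_k(|f|_{k,I}+\lambda^k|f|_{0,I})$. Integration in $t$ is bounded in each norm. The first term of $\eta$ is estimated by (3.4) and (3.5), and $q$ is estimated by (4.3). Composing these estimates, we find a fixed $c'$ such that
$$|\eta|_{k,I'}+|Z|_k\le C_k\tau^{-C_k}\Big(|\Phi|_{k+c',I}+(1+|Y|_{k+c'})\big(|\Phi|_{c',I}+\|g_0\|_{E_0}\big)\Big).$$
This gives (4.11) and (4.12) after $c$ is increased.

By (4.8) and (4.10), $\Phi+\Phi'(X)Z=\mathcal L_\eta\Phi$ on $I'\times\Omega$. Lemma 3.1, applied to the first two variations of $\kappa_X$, shows that $\Phi'$ and $\Phi''$ are bounded from the $c$-th norm to $C^1$. Taylor's formula gives (4.13). $\square$

## 5. Comparison from above

Special upper barriers for (1.1) were used in [CV11a], under the name of true supersolutions. There, part of the diffusion integral is used to compensate for the transport integral. We show that for $\phi_+^a$ with $\phi$ concave, the sum of the two kernels is nonnegative on the whole support.

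For a constant $c_1>0$,
$$\nabla K(z)=-c_1z|z|^{-n-2a},\qquad\Delta K(z)=2ac_1|z|^{-n-2a}\qquad(z\ne0).$$

**Hypothesis 5.1.** *$I=[t_0,t_1]$ and $\phi\in C^\infty(I\times\mathbb R^n)$. Moreover $D_x^2\phi\le-\mathrm{Id}$, $\phi(t,0)>0$, and $\phi+|x|^2$ is independent of $x$ outside a fixed ball.*

For $b=\phi_+^a$ and $p=K*b$, put
$$\mathcal N\phi=\partial_t\phi-\nabla\phi\cdot(\nabla p+x)-a^{-1}\phi_+(\Delta p+n),\tag{5.1}$$
the last term being read as $0$ where $\phi\le0$. The proof below shows that $\mathcal N\phi$ is continuous. On $\{\phi>0\}$ we have
$$\partial_tb-\operatorname{div}(b(\nabla p+x))=a\phi^{a-1}\mathcal N\phi.$$

**Theorem 5.2.** *Assume Hypothesis 5.1, and let $\mu$ be a weak solution of (1.3) on $I$ with $\mu(t_0)\le b(t_0)$. Let $\Gamma(t,x,y)$ be bounded and continuous, with*
$$0\le\Gamma(t,x,y)\le c_1\frac{\phi_+(t,y)+\frac12|x-y|^2}{|x-y|^{n+2a}}.\tag{5.2}$$
*If*
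$$\mathcal N\phi(t,x)+\int\Gamma(t,x,y)(b-\mu)(t,y)\,dy>0\quad\text{wherever }\phi(t,x)\ge0,\tag{5.3}$$
*then $\mu\le b$ on $I\times\mathbb R^n$.*

*Proof. Smooth barriers.* Choose $h\in C^\infty(\mathbb R)$ with $h(r)\ge\max\{1,r\}$, $h(r)=1$ for $r\le0$, and $h(r)=r$ for $r\ge2$. Put
$$\Theta(r)=2^a\exp\Big(a\int_2^r\frac{dr'}{h(r')}\Big).$$
Then $\Theta(r)\ge r_+^a$, with equality for $r\ge2$, and $\Theta(r)=\Theta(0)e^{ar}$ for $r\le0$. For $0<\varepsilon\le1$ let
$$b_\varepsilon=\varepsilon^a\Theta(\phi/\varepsilon),\qquad h_\varepsilon=\varepsilon h(\phi/\varepsilon),\qquad m_\varepsilon=ab_\varepsilon/h_\varepsilon,\qquad p_\varepsilon=K*b_\varepsilon.$$
Thus $b_\varepsilon\ge b$ is a Schwartz function of $x$, and
$$\nabla b_\varepsilon=m_\varepsilon\nabla\phi,\qquad\varepsilon\partial_\varepsilon b_\varepsilon=m_\varepsilon(h_\varepsilon-\phi)\ge m_\varepsilon\phi_-.\tag{5.4}$$

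Fix $\beta$ with $\max\{0,2a-1\}<\beta<a$. The functions $b_\varepsilon$ are bounded in $C^a$ and tend to $b$ in $C^\beta\cap L_1$. Hence $\nabla p_\varepsilon\to\nabla p$ uniformly.

Next, $h_\varepsilon$ is uniformly Lipschitz and $|D^2b_\varepsilon|\le Ch_\varepsilon^{a-2}$. The function $\Delta p_\varepsilon$ is a multiple of $(-\Delta)^ab_\varepsilon$. Splitting the singular integral at a small multiple of $h_\varepsilon(x)$, we get $|h_\varepsilon\Delta p_\varepsilon|\le Ch_\varepsilon^{s}$. Also $\Delta p_\varepsilon\to\Delta p$ uniformly on compact subsets of $\{\phi>0\}$. So $h_\varepsilon\Delta p_\varepsilon\to\phi_+\Delta p$ uniformly on $I\times\mathbb R^n$.

The left-hand side $\mathcal N_0$ of (5.3) is therefore continuous on $I\times\mathbb R^n$. It is $O(\langle x\rangle^2)$ and is positive on $\{\phi\ge0\}$. Hence there are $\Lambda,\theta>0$ with
$$\mathcal N_0+\Lambda\phi_-\ge\theta\langle x\rangle^2.$$
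We now let $\varepsilon$ depend on time, $\varepsilon=\varepsilon_0e^{\Lambda(t-t_0)}$. By (5.4), the residual $\mathcal R=\partial_tb_\varepsilon-\operatorname{div}(b_\varepsilon(\nabla p_\varepsilon+x))$ satisfies
$$\mathcal R\ge m_\varepsilon\big(\mathcal N\phi+\Lambda\phi_--o(1)\langle x\rangle\big)\qquad\text{as }\varepsilon_0\to0.\tag{5.5}$$

*The kernel.* The operator $\sigma\mapsto\operatorname{div}(b_\varepsilon\nabla K*\sigma)$ has, off the diagonal, the kernel
$$J(x,y)=c_1m_\varepsilon(x)\frac{\nabla\phi(x)\cdot(y-x)+2h_\varepsilon(x)}{|x-y|^{n+2a}}.$$
It can be negative only if $|\nabla\phi(x)|\,|x-y|\ge2\varepsilon$. Since $m_\varepsilon$ decays like a Gaussian, $J\ge-J_0(x)$ for some $J_0\in L_1$, depending on $\varepsilon_0$.

By concavity,
$$\nabla\phi(x)\cdot(y-x)\ge\phi(y)-\phi(x)+\tfrac12|x-y|^2.$$
Moreover $2h_\varepsilon-\phi\ge\varepsilon+\phi_-$. Hence (5.2) gives
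$$J\ge m_\varepsilon(x)(\Gamma-E),\qquad E=c_1\frac{(\phi_-(y)-\phi_-(x)-\varepsilon)_+}{|x-y|^{n+2a}}.$$
Where $E>0$ we have $\phi(y)<0$ and $\varepsilon\le\phi_-(y)-\phi_-(x)\le C\langle y\rangle|x-y|$, since $\phi_-$ is convex. Consequently, on this set,
$$E\le C\varepsilon^{-\beta}\langle y\rangle^2|x-y|^{1+\beta-n-2a},\qquad b_\varepsilon(y)\le C\varepsilon^ae^{a\phi(y)}.$$
It follows that $\int Eb_\varepsilon\,dy\le C\varepsilon^{a-\beta}$, uniformly in $x$.

*Conclusion.* Let $\sigma=\mu-b_\varepsilon$, so that $b-\mu\le\sigma_-\le b_\varepsilon$. By (5.5), for small $\varepsilon_0$,
$$\mathcal R+\int J\sigma_-\,dy\ge m_\varepsilon\big(\mathcal N_0+\Lambda\phi_--o(1)\langle x\rangle\big)\ge0.$$
Lemma A.1 and Gronwall's inequality give $\sigma_+=0$. Let $\varepsilon_0\to0$. $\square$

**Corollary 5.3.** *Let $\mu$ be a weak solution of (1.3) with $\int\mu=\int U$ and $\mu(0)\le U_{R_0}$, $R_0>1$. There is a $\gamma_0=\gamma_0(n,s,R_0)>0$ such that*
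$$\mu(t)\le U_{R(t)},\qquad R(t)=1+(R_0-1)e^{-\gamma_0t}.$$

*Proof.* Take $\phi=R(t)^2-|x|^2$, so that $\mathcal N\phi=2R\dot R$ for $|x|\le R$. Take
$$\Gamma=\tfrac12c_1\max\{|x-y|,2R_0\}^{2-n-2a}.$$
This function equals its maximum $\Gamma_0$ when $|x|,|y|\le R$. Hence the integral in (5.3) is at least $\Gamma_0(R^{n+2a}-1)\int U$. So (5.3) holds if $2R_0\gamma_0<\Gamma_0\int U$. $\square$

## 6. Smoothness of the free boundary

Under Hypothesis 4.1 we have $\rho=X_\#U=\phi_+^a$, where
$$\phi\circ X=(1-|x|^2)(\det DX)^{-1/a}.\tag{6.1}$$
Its dilations are $\rho_R=(\phi_R)_+^a$, with $\phi_R=R^2\phi(t,x/R)$. We take $\delta$ so small that $\phi$ satisfies Hypothesis 5.1, that $\phi\ge\frac12$ for $|x|\le\frac12$, and that $1\le2\phi-x\cdot\nabla\phi\le3$. Then
$$1\le\partial_R\phi_R\le6\qquad\text{for }1\le R\le2.\tag{6.2}$$

The argument is an improvement of flatness, in the spirit of Savin [S07]. An upper bound for $\mu$ gives a better approximation in a weak norm, and this in turn gives a better upper bound.

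### 6.1 From an upper bound to a weak approximation

Put $\alpha=\min\{s/n,a\}$.

**Lemma 6.1.** *Assume Hypothesis 4.1. Let $\mu$ be a weak solution of (1.3) on $I=[t_0,t_1]$, $1\le|I|\le2$, with $\int\mu=\int U$. Suppose that, for some $0<\varepsilon\le1$,*
$$\|\Phi(X)\|_{C^1(I\times\Omega)}\le\varepsilon,\qquad\mu\le\rho_{1+\varepsilon}\ \text{ on }I.\tag{6.3}$$
*Then there is a $g_0\in C_0^\infty(\Omega)$ with mean zero and $\|g_0\|_{E_0}\le C\varepsilon^{1/2+s/n}$, such that the field $\eta$ in (4.9) satisfies*
$$\Big|\int(\mu-\rho)\zeta-\int U\,(DX\eta)\cdot(\nabla\zeta)\circ X\Big|\le C\varepsilon^{1+\alpha}\|\zeta\|_{C^{k_0}}\tag{6.4}$$
*at every time in $I$, for all $\zeta\in C_0^\infty(\mathbb R^n)$.*

*Proof.* Define $f$ by $X_\#f=\mu-\rho$. It is bounded, has bounded support, and has integral zero. Both $\mu$ and $\rho$ lie below $\rho_{1+\varepsilon}$, so
$$\int|f|\le C\varepsilon,\qquad\Big|\int_\Omega f\Big|\le\int_{\mathbb R^n\setminus\Omega}|f|\le C\varepsilon^{1+a}.\tag{6.5}$$
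Since $\|K*|f|\|_\infty\le C\|f\|_{L_1}^{2s/n}\|f\|_\infty^{1-2s/n}$, we also have
$$\int|f|\,K*|f|\le C\varepsilon^{1+2s/n}.\tag{6.6}$$
Choose $g_0\in C_0^\infty(\Omega)$ with mean zero and $\|g_0-f(t_0)\|_{L_2(\Omega)}\le C\varepsilon^{1+a}$. Its $E_0$-norm is as stated, by (6.6).

Fix $t_*\in I$. By Proposition 4.2 $2^\circ$ with time reversed, there is a solution on $[t_*-2,t_*]$ of
$$\partial_t\psi=\Pi G_XB\psi,\qquad\psi(t_*)=\Pi(\zeta\circ X(t_*)),$$
with $\|\psi\|_{C^2}\le C\|\zeta\|_{C^{k_0}}$. Extend it in $x$ by $\mathcal E$, and normalize so that $\|\zeta\|_{C^{k_0}}=1$. By (4.10) and the symmetry of $B$ and $G_X$,
$$\frac d{dt}\langle g,\psi\rangle=-\int UQ^{-1}\Phi\cdot\nabla\psi.\tag{6.7}$$

Formula (4.7) defines $\Phi$ also outside $\Omega$, as a locally bounded function. Testing (1.3) with $\tilde\psi=\psi\circ X^{-1}$ gives, for almost every $t$,
$$\frac d{dt}\int f\psi=\int f\partial_t\psi-\int(U+f)Q^{-1}(\Phi+\nabla G_Xf)\cdot\nabla\psi.\tag{6.8}$$
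The term containing $U\Phi$ is the right-hand side of (6.7). We estimate the others.

The term containing $f\Phi$ is $O(\varepsilon^2+\varepsilon^{1+a})$, by (6.3) and (6.5).

The terms containing $f\partial_t\psi$ and $U\nabla G_Xf$ add up to $\int f(\partial_t\psi-G_XB\psi)$. The factor in parentheses is constant in $\Omega$. It is bounded on $\mathbb R^n$, since $|B\psi|\le Cd^{-s}$ and $K*e^+d^{-s}$ is bounded. So this sum is $O(\varepsilon^{1+a})$ by (6.5).

With $\sigma=\mu-\rho$, the remaining term is, up to sign,
$$\int\sigma\,(\nabla K*\sigma)\cdot\nabla\tilde\psi=\frac12\iint\nabla K(x-y)\cdot\big(\nabla\tilde\psi(x)-\nabla\tilde\psi(y)\big)\sigma(x)\sigma(y)\,dx\,dy.$$
The identity follows by mollifying $K$, since $\nabla K*\sigma\in L_2$ for almost every $t$. The expression is $O(\varepsilon^{1+2s/n})$ by (6.6).

Subtract (6.7) from (6.8) and integrate over $[t_0,t_*]$. We get $\int f\psi-\langle g,\psi\rangle=O(\varepsilon^{1+\alpha})$ at $t_*$. By (6.5), $\psi(t_*)$ can be replaced here by $\zeta\circ X(t_*)$. Since $g=-\operatorname{div}(U\eta)$, this is (6.4). $\square$

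### 6.2 From a weak approximation to an upper bound

Put $k_1=k_0+n+2$.

**Lemma 6.2.** *There are constants $c_2,C_2>0$ with the following property. Assume Hypothesis 4.1, and let $\mu$ be a weak solution of (1.3) on $I=[t_0,t_1]$. Suppose that, for some $\varepsilon'>0$,*
$$\|\Phi(X)\|_{C^1(I\times\Omega)}\le\varepsilon',\qquad\Big|\int(\mu-\rho)(t)\,\zeta\Big|\le\varepsilon'\|\zeta\|_{C^{k_0}}\quad(t\in I,\ \zeta\in C_0^\infty).\tag{6.9}$$
*Let $0<r\le\frac12$ and $\vartheta_0\ge0$, and set*
$$\vartheta(t)=\vartheta_0\exp\big(-c_2r^{-a}(t-t_0)\big)+C_2\varepsilon'r^{-k_1}.$$
*If $\vartheta(t_0)\le r$ and $\mu(t_0)\le\rho_{1+\vartheta_0}(t_0)$, then $\mu(t)\le\rho_{1+\vartheta(t)}(t)$ for $t\in I$.*

*Proof.* We apply Theorem 5.2 to $\phi_R$, with $R=1+\vartheta(t)$ and $b=\rho_R$.

Put $V=(DX^{-T}\Phi)\circ X^{-1}$. The continuity equation for $\rho$ gives
$$\mathcal N\phi=-V\cdot\nabla\phi-a^{-1}\phi\operatorname{div}V\quad\text{on }\{\phi\ge0\},$$
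so $|\mathcal N\phi|\le C\varepsilon'$ there. By scaling and (6.2), on $\{\phi_R\ge0\}$,
$$\mathcal N\phi_R=R^2(\mathcal N\phi)(t,x/R)+\dot\vartheta\,\partial_R\phi_R\ge-C\varepsilon'-6c_2r^{-a}\vartheta.$$

Choose $\Psi\in C^\infty(\mathbb R)$ with $0\le\Psi(v)\le v_+$, and $\Psi(v)=v$ for $v\ge1$. The function
$$\Gamma(t,x,y)=c_1\,r\,\Psi\big(\phi_R(t,y)/r\big)\,(r^2+|x-y|^2)^{-(n+2a)/2}$$
satisfies (5.2). Its $C^{k_0}$-norm in $y$ is $O(r^{-k_1})$, so
$$\int\Gamma(\rho-\mu)\,dy\ge-C\varepsilon'r^{-k_1}.$$

Next, $b\ge\rho$ everywhere, since $\phi\le\phi_R-\vartheta$. On $\{\phi_R\ge r\}$, concavity of the $a$-th power and $\vartheta\le r$ give
$$\phi_R(b-\rho)\ge a\vartheta\phi_R^a\ge a\vartheta r^a.$$
If $\phi_R(x)\ge0$, then by concavity this set contains the ball $\{(1-2r)x+2rz:|z|\le\frac12\}$. The ball has radius $r$ and lies within distance $Cr$ of $x$. Hence
$$\int\Gamma(b-\rho)\,dy\ge c_3r^{-a}\vartheta$$
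for a constant $c_3>0$. So (5.3) holds with $c_2=c_3/12$ and $C_2$ large. $\square$

### 6.3 The iteration

The loss of derivatives in Lemma 4.3 is handled by Nash–Moser smoothing, arranged as in Saint Raymond [SR89].

*Proof of Theorem 1.3.* Let $\varepsilon\le\frac12$, and put
$$\varepsilon_j=\varepsilon^{(1+\alpha/4)^j},\quad t_j=1-2^{-j},\quad\tau_j=2^{-j-2},\quad I_j=[t_j,2],\quad I_j'=[t_j+\tau_j,2].$$
All constants below are independent of $j$ and $\varepsilon$. We use repeatedly that $A^{(j+1)^2}\le C_{A,\theta}\,\varepsilon_j^{-\theta}$ for any $A\ge1$ and $\theta>0$.

We construct $X^j=\mathrm{id}+Y^j$, satisfying Hypothesis 4.1, such that $\rho^j=X^j_\#U$ obeys
$$\|\Phi(X^j)\|_{C^1(I_j\times\Omega)}\le\varepsilon_j,\qquad\mu\le\rho^j_{1+\varepsilon_j}\ \text{ on }I_j.\tag{6.10}$$
For $j=0$ take $Y^0=0$; then (6.10) holds by Corollary 5.3.

Suppose that $X^0,\dots,X^j$ have been constructed. Choose $g_0$ by Lemma 6.1, and let $\eta^j$, $Z^j$ be the fields of Section 4.2 for the intervals $I_j$, $I_j'$. Define
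$$Y^{j+1}=Y^j+\chi\,1_{\{w\le1/\varepsilon_j\}}(D)Z^j,$$
where $\chi\in C_0^\infty(\{|x|<2\})$ equals $1$ near $\overline\Omega$.

*High norms.* By (4.11), for $k\ge c$ and $i<j$,
$$1+|Y^{i+1}|_k\le C_k^{i+1}\varepsilon_i^{-c}(1+|Y^i|_k).$$
Since $\prod_{i<j}\varepsilon_i^{-1}\le\varepsilon_j^{-4/\alpha}$, another use of (4.11) gives
$$|\Phi(X^j)|_{k,I_j}+|\eta^j|_{k,I_j'}+|Z^j|_k\le C_k\varepsilon_j^{-1-4c/\alpha}\quad\text{for all }k.\tag{6.11}$$
The exponent is independent of $k$. Interpolation between (6.10) and (6.11) therefore gives $|\Phi(X^j)|_{k,I_j}\le C_{k,\theta}\varepsilon_j^{1-\theta}$ for all $k$ and all $\theta>0$.

By (4.12) it follows that $|\eta^j|_{0,I_j'}+|Z^j|_0\le C_\theta\varepsilon_j^{1/2+s/n-\theta}$. Interpolating again, and using $\alpha/2<s/n$, we obtain
$$|\Phi(X^j)|_{k,I_j}+|\eta^j|_{k,I_j'}+|Z^j|_k\le C_k\varepsilon_j^{(1+\alpha)/2}\quad\text{for all }k.\tag{6.12}$$
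The same holds at the earlier steps, so $|Y^{j+1}|_k\le C_k\varepsilon^{1/2}$. Thus $X^{j+1}$ satisfies Hypothesis 4.1 when $\varepsilon_*$ is small.

*The new errors.* Put $Z'=Y^{j+1}-Y^j$. Then
$$|Z'-Z^j|_{c,I_j'}\le\varepsilon_j|Z^j|_{c+1}\le C\varepsilon_j^{1+\alpha}.$$
By (4.13) and (6.12),
$$\|\Phi(X^{j+1})\|_{C^1(I_j'\times\Omega)}\le C\varepsilon_j^{1+\alpha}.$$
Moreover $\int\rho^{j+1}\zeta=\int U\,\zeta(X^j+Z')$. Taylor's formula and (6.4) now show that $X^{j+1}$ satisfies (6.9) on $I_j'$, with $\varepsilon'=C\varepsilon_j^{1+\alpha}$.

*The new upper bound.* By (6.1) and (6.12), $\|\phi^{j+1}-\phi^j\|_\infty\le C\varepsilon_j^{(1+\alpha)/2}$. For small $\varepsilon_*$, (6.2) and (6.10) therefore give $\mu\le\rho^{j+1}_{1+\vartheta_0}$ on $I_j$, with $\vartheta_0=\varepsilon_j^{1/2}$.

Apply Lemma 6.2 on $I_j'$ with $r=\varepsilon_j^{\alpha/(2k_1)}$. Its conditions $\vartheta\le r\le\frac12$ hold for small $\varepsilon_*$. For $t\ge t_j+2\tau_j=t_{j+1}$ we have
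$$\vartheta(t)\le\exp(-c_2r^{-a}\tau_j)+C\varepsilon_j^{1+\alpha/2}\le C'\varepsilon_j^{1+\alpha/2}.$$
For small $\varepsilon_*$, both this bound and $\varepsilon'$ are at most $\varepsilon_{j+1}$. So (6.10) holds for $j+1$. Only finitely many of the constants enter in the choice of $\varepsilon_*$.

*The limit.* By (6.12), $Y^j$ converges in every norm to a $Y$ with $|Y|_k\le C_k\varepsilon^{1/2}$. The associated function $\phi$ satisfies (1.4). By (6.10), $\mu\le\phi_+^a$ for $1\le t\le2$. The two functions have the same mass, so they are equal. $\square$

*Proof of Theorem 1.4.* Translate so that $0\in\operatorname{supp}u_0$, and pass to $\mu$ by (1.2). Then $\mu(0)\le U_{R_0}$ for some $R_0\ge2$ that depends only on the quantities in the statement.

By Corollary 5.3, $\mu(t')\le U_2$ at a time $t'=t'(n,s,R_0)$. A second application gives
$$\mu(t)\le U_{1+\varepsilon(t)},\qquad\varepsilon(t)=e^{-\gamma_0(t-t')}\quad(t\ge t'),$$
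with $\gamma_0=\gamma_0(n,s,2)$. As soon as $\varepsilon(t)\le\varepsilon_*$, Theorem 1.3 applies on $[t,t+2]$. It gives $\mu=\phi_+^a$ on $[t+1,t+2]$, with $D_x^2\phi\le-\mathrm{Id}$ and with the bounds (1.4). This proves $1^\circ$–$3^\circ$, with $\gamma=\gamma_0/2$.

For $4^\circ$, let $\tilde\mu$ be a weak solution that agrees with $\mu$ at a time $t''$ in the smooth range. On $[t'',t''+1]$ we have $\mu=\phi_+^a$, with $\mathcal N\phi=0$ on $\{\phi\ge0\}$. For $R=1+\theta(t-t'')$, $0<\theta\le1$, (6.2) gives $\mathcal N\phi_R\ge\theta$ on $\{\phi_R\ge0\}$. Theorem 5.2 with $\Gamma=0$ yields $\tilde\mu\le\mu_R$. Letting $\theta\to0$ and comparing masses, we get $\tilde\mu=\mu$ on this interval. The argument is repeated on the following intervals. $\square$

## Appendix A. A Kato inequality for weak solutions

**Lemma A.1.** *Let $\mu$ be a weak solution of (1.3) on $I=[t_0,t_1]$, and let $b\in C^\infty(I;\mathcal S(\mathbb R^n))$. Put $\sigma=\mu-b$ and*
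$$\mathcal R=\partial_tb-\operatorname{div}(b(\nabla K*b+x)),\qquad J(x,y)=\nabla b(x)\cdot\nabla K(x-y)+b(x)\Delta K(x-y).$$
*Suppose that $J\ge-J_0(x)$ for all $t\in I$, where $0\le J_0\in L_1$. Then for $t\in I$,*
$$\Big[\int\sigma_+\Big]_{t_0}^t\le\int_{t_0}^t\bigg(\|J_0\|_{L_1}\int\sigma_+-\int_{\{\sigma>0\}}\Big(\mathcal R+\int J(x,y)\sigma_-(y)\,dy\Big)dx\bigg)dt'.$$

*Proof.* With $v=\nabla K*\mu\in L_2(I;H^s)$ and $\mathcal A\sigma=\operatorname{div}(b\nabla K*\sigma)$, we have
$$\partial_t\sigma=\operatorname{div}(\sigma(v+x))+\mathcal A\sigma-\mathcal R.\tag{A.1}$$

*The form of $\mathcal A$.* For smooth bounded $\psi$ with bounded derivatives,
$$\langle\mathcal A\sigma,\psi\rangle=\lim_{r\to0}\iint_{|x-y|>r}J(x,y)\sigma(y)\big(\psi(x)-\psi(y)\big)\,dx\,dy.\tag{A.2}$$
To see this, replace $|z|^2$ by $|z|^2+r^2$ in $K$. The resulting kernel $J$ has integral zero in $x$. It equals an even function of $x-y$ times $b(y)$, plus a term that is $O(|x-y|^{1-n-2a})$ uniformly in $r$. So one can pass to the limit.

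The part $|x-y|>1$ of (A.2) converges absolutely for $\sigma\in L_1$ and $\psi\in L_\infty$. For fixed $x$ and $|x-y|<1$, Taylor's formula gives
$$J(x,y)-J(y,x)=\omega_x(x-y)+O(|x-y|^{2-n-2a}),\tag{A.3}$$
where $\omega_x(z)$ is odd and $O(|z|^{1-n-2a})$. By symmetrization and the Cauchy–Schwarz inequality, the part $|x-y|<1$ is therefore a bounded form on $H^a\times H^a$. Thus (A.2) makes sense for $\psi\in H^a\cap L_\infty$.

*The chain rule.* Let $H$ be smooth and nondecreasing, with $H=0$ on $(-\infty,0]$ and $H=1$ near $+\infty$. Put
$$\beta(r)=\int_0^rH,\qquad\gamma(r)=rH(r)-\beta(r).$$
We claim that
$$\Big[\int\beta(\sigma)\Big]_{t_0}^t=\int_{t_0}^t\Big(\langle\operatorname{div}v+n,\gamma(\sigma)\rangle+\langle\mathcal A\sigma,H(\sigma)\rangle-\int\mathcal R\,H(\sigma)\Big)dt'.\tag{A.4}$$

Mollify (A.1) in $x$ at scale $r$, indicated by a subscript, and multiply by $H(\sigma_r)$. The commutator with the linear field $x$ tends to zero in $L_1$, as in [DL89]. For $v$, the commutator identity of [CET94] gives
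$$\|(\sigma v)_r-\sigma_rv_r\|_{L_1}\le C\sup_{|z|\le2r}\|\sigma(\cdot+z)-\sigma\|_{L_2}\|v(\cdot+z)-v\|_{L_2}=o(r^{a+s})=o(r),$$
with norms over $I\times\mathbb R^n$. Since $|\nabla H(\sigma_r)|\le C/r$, this commutator makes no contribution in the limit.

The main transport terms equal $\int(\operatorname{div}v_r+n)\gamma(\sigma_r)$. Here $\operatorname{div}v_r\to\operatorname{div}v$ in $L_2(I;H^{-a})$. The functions $\gamma(\sigma_r)$ and $(H(\sigma_r))_r$ are uniformly bounded, and they converge in $L_1$ and weakly in $L_2(I;H^a)$. This proves (A.4).

*The limit.* Replace $H(r)$ by $H(r/\theta)$ and let $\theta\to0$. The functions $\gamma$ are uniformly Lipschitz and tend to zero. Hence $\gamma(\sigma)\to0$ in $L_1$ and in $L_2(I;H^a)$, by dominated convergence in the Gagliardo seminorm. So the first term on the right of (A.4) tends to zero.

For the second term, put
$$\begin{aligned}
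D(x,y)&=\gamma(\sigma(x))-\gamma(\sigma(y))-\sigma(y)\big(H(\sigma(x))-H(\sigma(y))\big)\\
&=\int_{\sigma(y)}^{\sigma(x)}(r-\sigma(y))H'(r)\,dr\ge0.
\end{aligned}$$
The functions $D$ are uniformly bounded and converge to
$$D_*=\sigma_-(y)1_{\{\sigma(x)>0\}}+\sigma_+(y)1_{\{\sigma(x)\le0\}}.$$
By (A.3), the part $|x-y|<1$ of $\langle\mathcal A\sigma,H(\sigma)\rangle$ equals
$$-\iint_{|x-y|<1}JD+O\Big(\int\gamma(\sigma)\Big).$$
Use Fatou's lemma for $J_+$, and dominated convergence for $J_-$ and for the part $|x-y|>1$. After integration in time, the upper limit of the second term in (A.4) is at most the integral of $-\iint JD_*$. Finally,
$$-\iint J(x,y)\sigma_+(y)1_{\{\sigma(x)\le0\}}\,dx\,dy\le\|J_0\|_{L_1}\int\sigma_+,$$
which gives the assertion. $\square$
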